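\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\cL}{\mathcal L}

\title[Distortion in polynomial free-by-cyclic groups]{Subgroup distortion in free-by-cyclic groups with polynomially growing monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G=F\rtimes_\phi\Z$, where $\phi$ is a polynomially growing automorphism of degree $d$ of a finitely generated free group. We prove that the distortion of a finitely generated subgroup of $G$ is either one of $n,n^2,\dots,n^{d+1}$ or at least exponential. An algebraic criterion separates the two alternatives and gives the exponent. For $d=1$, Nguyen showed that the second alternative produces only $2^n$. We show that every $G$ with $d\ge2$ has free subgroups of finite rank with distortion $2^{n^\theta}$ for each rational $\theta\ge1$, and with busy beaver distortion, which is the largest possible. Hence all these groups, among them a one-relator group, have unsolvable subgroup membership problem. We also construct a hyperbolic one-relator free-by-cyclic group with a free subgroup of finite rank whose membership problem is unsolvable.
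\end{abstract}

\maketitle

\section{Introduction}

A finitely generated subgroup $H$ of a finitely generated group $G$ carries two word metrics. They are compared by the \emph{distortion}
\[
\Delta^G_H(n)=\max\{\,|h|_H : h\in H,\ |h|_G\le n\,\},
\]
which we consider up to the equivalence $\simeq$ of Section~\ref{sub:conv}. One calls $H$ \emph{undistorted} if $\Delta_H^G\simeq n$. When $G$ has solvable word problem, membership in $H$ is decidable exactly when $\Delta^G_H$ has a recursive upper bound.

We study $G=F\rtimes_\phi\Z$ with $F$ free of finite rank. If $\phi$ grows linearly, Nguyen \cite{Ngu26} proved that every finitely generated subgroup has distortion $n$, $n^2$ or $2^n$, and determined which case occurs. For polynomial growth of degree $d\ge2$, the fibre $F$ has distortion $n^{d+1}$ \cite{Ger94,Mac02}, and the hydra groups of Dison and Riley \cite{DR13} have subgroups distorted like the Ackermann function $A_{d+1}$. The following question is left open in \cite[Section~1.4]{Ngu26}.

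\begin{ques}
Suppose that $\phi$ has polynomial growth of degree $d\ge2$. Which finitely generated subgroups of $G$ are undistorted, and how distorted can the others be?
\end{ques}

Our answer has two parts.
\begin{itemize}
\item Below $2^n$ there is a complete classification, valid in every degree (Theorem~\ref{thm:A}).
\item Above $2^n$, every group of degree at least two can simulate arbitrary computations, and its subgroups attain the largest distortion compatible with a solvable word problem (Theorem~\ref{thm:B} and Corollary~\ref{cor:wild}).
\end{itemize}

\subsection{Dilations and horizontal subgroups}
The next two notions play the roles of the dilation homomorphisms and horizontal components of \cite{Ngu26}, whose names we borrow. They do not refer to a splitting of $G$.

\begin{defn}
Let $H\le G$ be finitely generated.
\begin{enumerate}
\item A \emph{dilation} of $H$ consists of $c\in G\setminus F$, $g\in G$ and positive integers $p\ne p'$ such that $H\cap\langle c\rangle=1$ and $c^{pk}gc^{-p'k}\in H$ for all $k\in\Z$.
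\item A subgroup $P\le G$ not contained in $F$ is \emph{horizontal} for $H$ if $K=H\cap P$ is finitely generated and normal in $P$, with $P/K\cong\Z$.
\end{enumerate}
\end{defn}

If $\phi$ has polynomial growth of degree $d$, we shall see that $K$ is free and that the monodromy of $P=K\rtimes\Z$ has polynomial growth of some degree $\deg P\le d$. Let $e(H)$ be the maximum of $\deg P$ over all horizontal subgroups, with $e(H)=0$ if there are none.

\subsection{Main results}

\begin{thm}\label{thm:A}
Let $\phi$ be polynomially growing of degree $d\ge0$, and let $H\le G=F\rtimes_\phi\Z$ be finitely generated.
\begin{enumerate}
\item If $H$ has no dilation, then $\Delta^G_H(n)\simeq n^{e(H)+1}$.
\item If $H$ has a dilation, then $\Delta^G_H(n)\succeq2^n$.
\end{enumerate}
Thus $H$ is undistorted if and only if it has no dilation and $e(H)=0$. Each of $n,n^2,\dots,n^{d+1}$ occurs in $G$.
\end{thm}

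To describe what happens in case (2) we use \emph{counter machines}. Such a machine $M$ has finitely many states and finitely many counters with values in $\mathbb N$. A step is determined by the state and by which counters vanish; it changes the state and adds $0$ or $\pm1$ to each counter. On input $k$, the first counter starts at $k$ and the others at $0$. Let $\spc(k)$ be the supremum of the sum of the counters during this run. The \emph{space function} of $M$ is
\[
S(n)=\max\bigl(\{n\}\cup\{\spc(k): k\le n,\ M\text{ halts on }k\}\bigr).
\]

\begin{thm}\label{thm:B}
Let $\phi$ be polynomially growing of degree $d\ge2$, and let $S$ be the space function of a counter machine. Let $f(n)=2^{S(n)}$ or $f(n)=2^{S(2^n)}$. Then $G=F\rtimes_\phi\Z$ has a free subgroup $H$ of finite rank with
\[
f\ \preceq\ \Delta^G_H\ \preceq\ f^{\,C}\qquad\text{for some constant }C.
\]
\end{thm}

The space function of a deterministic Turing machine is defined in the same way, counting tape cells and using binary inputs of length at most $n$. The \emph{busy beaver function} $\BB$ is the space function of a universal machine which, on input $1^i0w$, simulates the $i$-th machine on $w$. It eventually exceeds every recursive function.

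\begin{cor}\label{cor:wild}
Let $G$ be as in Theorem~\ref{thm:B}.
\begin{enumerate}
\item For each rational $\theta\ge1$, some finitely generated subgroup has distortion $\simeq2^{n^\theta}$.
\item Let $f$ be non-decreasing, with $f(n)\ge n$ and $2^f\preceq f$. Some finitely generated subgroup has distortion $\simeq f$ if and only if $f$ is equivalent to the space function of a deterministic Turing machine.
\item Every finitely generated subgroup has distortion $\preceq\BB$, and one has distortion $\simeq\BB$.
\item Every recursively enumerable Turing degree is the degree of the membership problem of a finitely generated subgroup. No algorithm computes a finite presentation of a subgroup of $G$ from a finite generating set.
\end{enumerate}
The subgroups realizing these functions and degrees can be taken to be free.
\end{cor}

For $d=0$ all finitely generated subgroups are undistorted \cite[Lemma~8.6]{Lin25}, and for $d=1$ we have the trichotomy of \cite{Ngu26}. So the threshold is exact.

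\begin{cor}
For $\phi$ polynomially growing of degree $d$, the following are equivalent: $d\le1$; only finitely many distortion functions occur in $G$, up to $\simeq$; every finitely generated subgroup of $G$ has solvable membership problem.
\end{cor}

\subsection{Beyond polynomial growth}
Both phenomena persist when $\phi$ grows exponentially.

\begin{cor}\label{cor:all}
Let $\phi$ be any automorphism of $F$, and let $H\le F\rtimes_\phi\Z$ be finitely generated. If $\log\Delta^G_H(n)=o(n)$, then $\Delta^G_H(n)\simeq n^j$ for an integer $j\ge1$.
\end{cor}

\begin{thm}\label{thm:hyp}
There is a hyperbolic one-relator group $F\rtimes_\phi\Z$ for which parts \textup{(2)--(4)} of Corollary~\ref{cor:wild} hold, again with free subgroups. In particular, a free subgroup of finite rank of a hyperbolic group can have non-recursive distortion and unsolvable membership problem.
\end{thm}

Two things are not settled here. Among the functions $f\succeq2^n$ that fail $2^f\preceq f$, we realize many but do not characterize those that occur. Nor do we determine which groups with exponentially growing monodromy have solvable membership problem.

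\subsection{Comparison with earlier work}
For $d=1$, Theorem~\ref{thm:A} is contained in \cite{Ngu26}. The use of products of slopes comes from there and from the work of Hruska and Nguyen on graph manifolds \cite{HN19}. The difficulty in higher degree is that edge groups at one level of the hierarchy act loxodromically at the next. We therefore control the orbits in $H\backslash G$ of all cyclic subgroups not contained in $F$.

Linton \cite{Lin25} records as open both the membership problem and effective coherence for mapping tori of free groups, as well as effective coherence for one-relator groups. Corollary~\ref{cor:wild} and Theorem~\ref{thm:hyp} answer these questions negatively. They also show that subgroup membership is unsolvable for one-relator groups; for submonoids this is a theorem of Gray \cite{Gra20}.

The work closest to Theorem~\ref{thm:B} is that of Kazachkov \cite{Kaz26}, who finds free subgroups with unsolvable membership problem in right-angled Artin groups defined by cycles of length at least five. Following Conway \cite{Con72}, he encodes a counter machine by pairs of arithmetic progressions. He realizes each pair on a cylinder, and turns an unsolvable double coset problem into a membership problem by extending a centralizer. Section~\ref{sec:real} uses the same devices. However, his groups are incoherent and so embed in no free-by-cyclic group, and his double cosets involve a free group of rank two. We have only cyclic edge groups, so the whole computation must be driven by a single element. For this we make it reversible by the tree traversal of Lange, McKenzie and Tapp \cite{LMT00}. The role of such double cosets in membership problems goes back to \cite{KWM05}.

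In hyperbolic groups, unsolvable membership is classical \cite{Rip82}, and Dani and Riley \cite{DR26} realize a wide range of complexity functions as distortions. Those subgroups are not finitely presented. For free subgroups, distortion at least Ackermannian was obtained in \cite{BDR13} and distortion $2^{n^\theta}$ in \cite{DR25}.

\subsection{Outline}
Section~\ref{sec:prelim} collects background. Sections~\ref{sec:lines} and~\ref{sec:tame} prove Theorem~\ref{thm:A} and Corollary~\ref{cor:all}. Section~\ref{sec:machines} converts a counter machine into a permutation of $\Z$, and Section~\ref{sec:real} converts that permutation into a subgroup of an amalgam $\Gamma$. In Section~\ref{sec:quad} we find $\Gamma$ in every group of degree at least two. Section~\ref{sec:ex} gives the one-relator examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}\label{sub:conv}
We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$ and all $n$, and $f\simeq g$ if also $g\preceq f$. The letter $C$ denotes a constant that may change from one occurrence to the next. Groups act on trees on the left and on coset spaces on the right. If $K\le H\le G$ and $K$ is undistorted in $H$, then $\Delta^G_K\preceq\Delta^G_H$.

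\subsection{Free-by-cyclic groups}
A \emph{free-by-cyclic group} is a group $G=F\rtimes_\phi\Z$ with $F$ free of finite rank, possibly trivial. Let $q\colon G\to\Z$ be the projection. The \emph{degree} of a polynomially growing $\phi$ is the largest degree of growth of a conjugacy class. We call $\phi$ \emph{UPG} if it is polynomially growing and unipotent on $H_1(F;\Z)$. We use the following facts.
\begin{enumerate}
\item[(F1)] Polynomial growth of the monodromy, and its degree $\deg G$, depend only on the group $G$ and are unchanged in finite index subgroups \cite{Mac02}, \cite[Section~3]{Mut24}. A polynomially growing automorphism has a UPG power \cite{BFH00}.
\item[(F2)] If $P\le G$ is free-by-cyclic, then $P\cap F$ is finitely generated and $P$ is undistorted \cite[Lemmas~3.5 and~4.1]{Mut24}. So if $G$ has degree $d$, then $P$ has degree at most $d$. Every degree from $0$ to $d$ occurs in this way \cite[Theorem~2.4 and Corollary~2.5]{Mut24}.
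\item[(F3)] If $G$ has degree $d$, then $\Delta^G_F\simeq n^{d+1}$ \cite{Ger94,Mac02}; see \cite[Section~10.1]{Ngu26}. In all cases $\Delta^G_F\preceq2^n$.
\item[(F4)] Suppose a group splits as a finite graph of groups with infinite cyclic edge groups. Let $\psi$ be a homomorphism to $\Z$ that is non-zero on each edge group and has finitely generated free kernel on each vertex group. Then $\ker\psi$ is finitely generated and free, since it acts on the Bass--Serre tree with finite quotient and trivial edge stabilizers.
\end{enumerate}

\subsection{Splittings and coset spaces}\label{sub:split}
Let $\phi$ be UPG and $F\neq1$. Removing the top edge of an upper triangular representative \cite[Theorem~1.1]{BFH05} gives
\begin{equation}\label{eq:split}
G=\langle V,a\mid a^{-1}za=z'\rangle\ \text{ with }a\in F,\qquad\text{or}\qquad G=V*_{z=z'}V',
\end{equation}
where $q(z)=q(z')=1$. The vertex groups are mapping tori of UPG automorphisms of the proper free factors $V\cap F$ and $V'\cap F$, which are non-trivial in the amalgam case. To treat both cases together, put $V'=V$ in the first and $a=1$ in the second. Let $T$ be the Bass--Serre tree and $o$ the base vertex, with stabilizer $V$. Note that $q$ is injective on every edge stabilizer.

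Each $g\in G$ has a \emph{reduced form} $v_0a^{\varepsilon_1}v_1\cdots a^{\varepsilon_m}v_m$, with \emph{syllables} $v_i$ in the vertex groups and no subword $a^{-1}z^ja$ or $az'^ja^{-1}$. In an amalgam, the letters $a^{\pm1}$ merely record changes of factor. Choose generators, including $z$ and $z'$, on which $|q|\le1$. Removing such a subword then never lengthens a word. So we may, and always do, choose reduced forms with
\begin{equation}\label{eq:length}
m+\textstyle\sum_i|v_i|\le C|g|+C .
\end{equation}

Let $H\le G$ be finitely generated, and give $X=H\backslash G$ the metric of the Schreier graph. The \emph{vertex spaces} are the $V$-orbits and the $V'$-orbits in $X$. For an amalgam we keep these apart by using two copies of $X$. An \emph{$a$-edge} joins $x$ to $xa$. Vertex spaces, and $\langle z\rangle$-orbits of $a$-edges, correspond to vertices and edges of $H\backslash T$. The vertex stabilizers $H_v$ are finitely generated \cite[Theorem~1.3]{HW21}. They are undistorted in $H$, because an excursion away from $v$ represents an element of an edge group, whose length is bounded linearly by means of $q$.

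A \emph{core} is a finite connected subgraph $\Lambda\subset H\backslash T$ whose preimage $T_\Lambda\subset T$ is connected and contains $o$. Cores exist, and every finite subgraph lies in one. A reduced path in $X$ with both ends over $\Lambda$ stays over $\Lambda$.

\begin{lem}\label{lem:cross}
Let $E$ be an edge of $T$ with $H_E=1$, and let $o'$ be a vertex. If $h,h'\in H$, $y$ is a generator of $H$ or its inverse, and $h'E\subset[ho',hyo']$, then $|h^{-1}h'|_H\le C$. Consequently $h'E\subset[o',ho']$ implies $|h'|_H\le|h|_H+C$.
\end{lem}

\begin{proof}
The edge $h^{-1}h'E$ lies in a fixed finite set, and it determines $h^{-1}h'$. For the last assertion, cover $[o',ho']$ by the geodesics coming from a shortest word for $h$.
\end{proof}

\section{Lines in the coset space}\label{sec:lines}

In this section $\phi$ is UPG, $H\le G$ is finitely generated and $X=H\backslash G$.

A \emph{line} is a map $\ell\colon\Z\to X$, $\ell(k)=xc^k$, with \emph{direction} $c=c_\ell\in G\setminus F$. It is \emph{open} if it is injective, and \emph{closed} otherwise. Two open lines are \emph{parallel with slope $p'/p$}, where $p,p'\ge1$, if for some $g\in G$
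\[
\ell(pk)\,g=\ell'(p'k)\qquad\text{for all }k\in\Z .
\]
Parallelism is an equivalence relation, and slopes multiply. Passing to the parallel line $\ell(k)g$ conjugates the direction, and every open line is parallel to one of the form $Hc^k$. Thus $H$ has a dilation if and only if some open line is parallel to itself with slope different from $1$.

\begin{defn}
We call $H$, or $X$, \emph{tame} if for all open lines $\ell,\ell'$ there are $C,p\ge1$ such that the following hold for all $k,k'\ge0$.
\begin{enumerate}
\item[(T1)] $|k-k'|\le C\dist(\ell(k),\ell(k'))+C$.
\item[(T2)] If $\ell$ and $\ell'$ are not parallel, then $k+k'\le C\dist(\ell(k),\ell'(k'))+C$.
\item[(T3)] The pointwise stabilizer $K_\ell\le G$ of $\ell(p\Z)$ is finitely generated. It contains every $g$ that fixes a point $\ell(pk)$ with $k\ge C|g|$.
\end{enumerate}
\end{defn}

In (T3) one may replace $p$ by a multiple without changing $K_\ell$. All three conditions are preserved when a line is replaced by a parallel one; for (T3), the stabilizers of corresponding points are conjugate by a fixed element. By (T1), a tame subgroup has no dilation.

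\begin{prop}\label{prop:dich}
Either $H$ is tame, or $H$ has a dilation and $\Delta^G_H\succeq2^n$.
\end{prop}

The proof, by induction on the rank of $F$, fills this section. If $F=1$, then either there is no open line or $X=\Z$, and $H$ is tame. Otherwise split $G$ as in \eqref{eq:split}. Suppose some $H_v$ is not tame in $G_v$. By induction it has a dilation and at least exponential distortion there. Both properties pass to $H$, the second because $H_v$ is undistorted in $H$. So we assume from now on that \emph{all vertex spaces are tame}.

\subsection{The slope graph}
Fix a core $\Lambda$. Over each edge of $\Lambda$ choose one $a$-edge, from $x$ to $xa$, and consider the four \emph{edge lines} $xz^{\pm k}$ and $xaz'^{\pm k}$. We say that $xz^{k}$ is \emph{glued} to $xaz'^{k}$, and $xz^{-k}$ to $xaz'^{-k}$. Let $\cL$ be the family of all edge lines, together with finitely many further lines lying in vertex spaces over $\Lambda$ and having directions in the corresponding vertex groups.

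Two open lines of $\cL$ are \emph{locally parallel} if they lie in the same vertex space and are parallel there. By tameness their slope is then unique. The \emph{slope graph} $\Theta$ has the open lines of $\cL$ as vertices. It has a \emph{gluing edge} of slope $1$ for each glued pair, and a \emph{local edge}, labelled by the slope, for each pair of distinct locally parallel lines.

\begin{lem}\label{lem:exp}
If the product of the slopes along some closed path in $\Theta$ is not $1$, then $H$ has a dilation and $\Delta^G_H\succeq2^n$.
\end{lem}

\begin{proof}
Take a shortest such path, oriented so that the product $\lambda$ exceeds $1$. It visits no vertex twice. Its edges are alternately gluing and local, since consecutive local edges can be merged and consecutive gluing edges cancel. Start it at a line $\ell$, along a gluing edge. After conjugating $H$, and exchanging $(V,z,a)$ with $(V',z',a^{-1})$ if necessary, we have $\ell(k)=Hc^k$ with $c=z^{\pm1}$.

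Going round the path gives a word $g=av_1a^{\varepsilon_2}v_2\cdots a^{\varepsilon_m}v_m$ and $p\ge1$ such that $\ell(k)g=\ell(\lambda k)$ for all $k\in p\Z$. This is a dilation. For $k>0$, the path labelled $g$ from $\ell(k)$ meets the successive lines at positive parameters. The word $g$ is cyclically reduced. Indeed, a syllable lying in an edge group between cancelling letters would join two edge lines that run through the same orbit in the same direction, and these would be equal.

Let $k_0=p$, and let $k_{i+1}$ be the least multiple of $p$ with $k_{i+1}\ge\lambda k_i$. Put $g_0=c^p$ and $g_{i+1}=g_i\,g\,c^{k_{i+1}-\lambda k_i}$. Then $Hg_n=\ell(k_n)$, and $g_n$ is a reduced word of length at most $Cn$. Its path crosses the $a$-edge at $\ell(j)$ exactly once for each $j=k_0,\dots,k_{n-1}$, and otherwise only for $j<0$, along the reverse of $\ell$. Let $E$ be the edge $[o,ao]$ of $T$, or $[o,o']$ with $o'$ the base vertex of $V'$ in the amalgam case. Its stabilizer is $\langle z\rangle$, so $H_E=1$. A crossing at $\ell(j)$ corresponds to an edge $h_jE$ of $[o,g_no]$, where $h_j\in H$ is a prefix of $g_n$ multiplied by $c^{-j}$. Hence
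\begin{equation}\label{eq:qh}
|q(h_j)+j\,q(c)|\le Cn .
\end{equation}

The element $w=c^pgc^{-\lambda p}g^{-1}$ fixes $\ell(p\Z)$ pointwise, and $q(w)\ne0$. So $h=g_nwg_n^{-1}$ is a non-trivial element of $H$ with $|h|_G\le Cn$. Let $r=\dist(o,wo)$, $i=n-r-1$ and $E'=h_{k_i}E$. Since $h$ moves $g_no$ by $r$, the edge $E'$ separates $o$ from $hg_no$.

Suppose that $E'$ does not separate $o$ from $ho$. Then $E'\subset h[o,g_no]$, so $h^{-1}h_{k_i}=h_j$ for some crossing, and $j\neq k_i$ because $h\ne1$. Applying $q$ and \eqref{eq:qh} gives $|k_i-j|\le Cn$. But $|k_i-j|\ge(1-\lambda^{-1})k_i$ and $k_i\ge\lambda^i$, which is a contradiction for large $n$. Therefore $E'\subset[o,ho]$. Lemma~\ref{lem:cross} and \eqref{eq:qh} now give $|h|_H\ge|h_{k_i}|_H-C\ge\lambda^n/C-Cn$.
\end{proof}

We assume from now on that, for every choice of $\Lambda$ and $\cL$, all closed paths in $\Theta$ have slope product $1$. It remains to show that $H$ is tame.

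\subsection{Lines in vertex spaces}\label{sub:elliptic}
By this assumption we can choose integers $p_\ell\ge1$ for the open lines $\ell\in\cL$ with three properties. They agree on glued lines. Condition (T3) holds for $\ell$ in its vertex space with $p=p_\ell$. Finally, whenever $\ell$ and $\ell'$ are locally parallel, some element $g$ of the vertex group satisfies
\begin{equation}\label{eq:trans}
\ell(p_\ell k)\,g=\ell'(p_{\ell'}k)\qquad\text{for all }k\in\Z .
\end{equation}
We call any $g\in G$ satisfying \eqref{eq:trans} a \emph{transition} from $\ell$ to $\ell'$. It is \emph{local} if the lines lie in one vertex space and $g$ lies in its group. The letters $a^{\pm1}$ are transitions between glued lines. If $g$ is a transition, then so is $c_\ell^{p_\ell k}gc_{\ell'}^{-p_{\ell'}k}$ for each $k$.

A \emph{marked point} is a pair $(\ell,j)$ with $\ell\in\cL$ and $j\ge0$, where $j$ is less than the period of $\ell$ if $\ell$ is closed. It marks $\ell(j)$. We also regard the base point of $X$ as marked, with $j=0$ on a closed line. The two ends of an $a$-edge over $\Lambda$ can be marked on glued lines with the same $j$.

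\begin{lem}\label{lem:syll}
There is $C_0$ with the following property. Let $(\ell,j)$ and $(\ell',j')$ be marked points of one vertex space, and let $\ell(j)v=\ell'(j')$ with $v$ in the vertex group. Then either $j+j'\le C_0(|v|+1)$, in which case we call $v$ \emph{low}, or the following hold: $\ell$ and $\ell'$ are open, $|j/p_\ell-j'/p_{\ell'}|\le C_0(|v|+1)$, and $c_\ell^{j}vc_{\ell'}^{-j'}$ is a local transition from $\ell$ to $\ell'$.
\end{lem}

\begin{proof}
We apply (T1)--(T3) in the vertex space. If one line is closed, then $v$ is low by (T1). If both are open but not locally parallel, then $v$ is low by (T2). Otherwise fix a local transition $g$ from $\ell$ to $\ell'$. The point $\ell'(j')$ is at bounded distance from $\ell(p_\ell\lfloor j'/p_{\ell'}\rfloor)$, so (T1) bounds $|j/p_\ell-j'/p_{\ell'}|$ as claimed. Let $k=\lfloor j/p_\ell\rfloor$. The element $v'=c_\ell^{\,j-p_\ell k}\,v\,c_{\ell'}^{\,p_{\ell'}k-j'}$ has length at most $C(|v|+1)$, and $v'g^{-1}$ fixes $\ell(p_\ell k)$. If $v$ is not low and $C_0$ is large, (T3) shows that $v'g^{-1}$ fixes $\ell(p_\ell\Z)$ pointwise. So $v'$ is a local transition, and so is $c_\ell^{p_\ell k}v'c_{\ell'}^{-p_{\ell'}k}=c_\ell^jvc_{\ell'}^{-j'}$.
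\end{proof}

Consider a reduced path with label $g=v_0a^{\varepsilon_1}\cdots a^{\varepsilon_m}v_m$ between marked points $(\ell,j)$ and $(\ell',j')$. It stays over $\Lambda$, so each $v_i$ runs between marked points $(\ell_i,j_i)$ and $(\ell_i',j_{i+1})$, with $\ell'_i$ glued to $\ell_{i+1}$. Since $z^{-k}az'^k=a$, we have
\begin{equation}\label{eq:kappa}
c_\ell^{\,j}\,g\,c_{\ell'}^{-j'}=\kappa_0a^{\varepsilon_1}\kappa_1\cdots a^{\varepsilon_m}\kappa_m,\qquad \kappa_i=c_{\ell_i}^{\,j_i}\,v_i\,c_{\ell_i'}^{-j_{i+1}} .
\end{equation}

\begin{lem}\label{lem:elliptic}
The open lines of $\cL$ satisfy \textup{(T1)--(T3)} in $X$, with $p=p_\ell$.
\end{lem}

\begin{proof}
Fix a component $\Theta_0$ of $\Theta$. Put $\eta(\ell,j)=j/p_\ell$ if $\ell\in\Theta_0$, and $\eta(\ell,j)=0$ otherwise. Crossing an $a$-edge does not change $\eta$. By Lemma~\ref{lem:syll}, a syllable $v$ changes it by at most $C(|v|+1)$. By \eqref{eq:length}, $\eta$ varies by at most $C|g|+C$ along a reduced path labelled $g$. This gives (T1). It also gives (T2), because lines in the same component are parallel.

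Let $K$ be the group of all products of local transitions and letters $a^{\pm1}$ that are read along closed sequences of lines based at $\ell$. Then $K\le K_\ell$. The local transitions between two given lines form a coset of a finitely generated group, and $\Theta$ is finite, so $K$ is finitely generated. Conjugating such a product by $c_\ell^{p_\ell}$ replaces each local transition by another one, so $c_\ell^{p_\ell}$ normalizes $K$.

Let $g\ne1$ fix $\ell(p_\ell k)$, and take $\Theta_0\ni\ell$. Then $\eta\ge k-C|g|$ along the reduced path of $g$. If $k/|g|$ is large enough, no syllable is low. By Lemma~\ref{lem:syll} and \eqref{eq:kappa}, $c_\ell^{p_\ell k}gc_\ell^{-p_\ell k}\in K$, so $g\in K$. This applies to every $g\in K_\ell$ once $k$ is large. Hence $K=K_\ell$, and (T3) follows.
\end{proof}

An open line with elliptic direction is parallel to a line in a vertex space, and any two such lines can be put in $\cL$. So (T1)--(T3) hold for all open lines with elliptic direction.

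\subsection{Loxodromic lines}
Fix a core $\Lambda$, and let $\ell(k)=Hc^k$ be open, with $c$ loxodromic of translation length $\tau$. If the attracting ray of the axis of $c$ does not eventually lie in $T_\Lambda$, then $\dist(c^ko,T_\Lambda)=\tau k+O(1)$ for $k\ge0$. In that case we call $\ell$ \emph{escaping}.

\begin{lem}
If $\ell$ is not escaping, then it is parallel to an edge line.
\end{lem}

\begin{proof}
Replace $\ell$ by a parallel line whose direction $c$ is cyclically reduced and begins with $a^{\pm1}$. For large $k$, the point $\ell(k)$ is marked, say by $(\ell_k,j_k)$ with $\ell_k$ an edge line. Since $\ell$ is injective, $j_k\to\infty$. By the pigeonhole principle there are arbitrarily large $k$ and bounded $r>0$ such that $\ell_k=\ell_{k+r}=:\ell'$ and $r':=j_{k+r}-j_k\in p_{\ell'}\Z$. The integer $r'$ is non-zero, and it is bounded by (T1) for $\ell'$. So $c^rc_{\ell'}^{-r'}$ has bounded length and fixes $\ell'(j_k)$. Conjugating by a bounded power of $c_{\ell'}$ and using (T3), we see that it fixes $\ell'(j_k+p_{\ell'}\Z)$ pointwise if $k$ is large. Therefore $\ell(k+ri)=\ell'(j_k+r'i)$ for all $i\in\Z$, and $\ell$ is parallel to $\ell'$ or to its reverse.
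\end{proof}

The next lemma completes the proof of Proposition~\ref{prop:dich}.

\begin{lem}
If $\ell$ is escaping and $\ell'$ is any open line, then \textup{(T1)--(T3)} hold.
\end{lem}

\begin{proof}
We use two observations.

(a) If $u\in G$ fixes two edges $E$ and $cE$, then $u$ commutes with $c$. Indeed, $u$ and $c^{-1}uc$ both fix $E$ and have the same image under $q$.

(b) Let $x,x'\in T$ lie at distance at least $R$ from $T_\Lambda$, and let $h\in H$. Since $T_\Lambda$ is $H$-invariant, $h$ maps the geodesic from $T_\Lambda$ to $x$ to one that agrees with the geodesic from $T_\Lambda$ to $x'$ for a length of at least $R-\dist(hx,x')$.

The function $Hg\mapsto\dist(go,T_\Lambda)$ is Lipschitz on $X$ and equals $\tau k+O(1)$ at $\ell(k)$. This proves (T1).

For (T3), let $g\ne1$ fix $\ell(k)$. Then $h=c^kgc^{-k}\in H$ moves $c^ko$ by at most $C|g|$. If $k/|g|$ is large, (b) shows that $h$ fixes two prescribed edges $E,cE$ of the axis. By (a), $g=h$ lies in $H_E$ and commutes with $c$, so it fixes $\ell$ pointwise. Thus (T3) holds with $p=1$, and $K_\ell\le H_E$ is cyclic.

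For (T2), write $\delta=\dist(\ell(k),\ell'(k'))$. If $\ell'$ is parallel to a line in a vertex space, the Lipschitz function above is bounded on $\ell'$. So $k\le C\delta+C$, and then $k'\le C\delta+C$ by (T1) for $\ell'$.

It remains to treat an escaping line $\ell'(k)=Hc'^k$, with translation length $\tau'$. Suppose that the inequality in (T2) fails for every $C$. Then there is a sequence of triples $(k,k',h)$, with $h\in H$ and $k+k'\to\infty$, such that
\begin{equation}\label{eq:close}
\dist_G(hc^k,c'^{k'})=o(k+k') .
\end{equation}
Comparing distances to $T_\Lambda$ gives $\tau k-\tau'k'=o(k+k')$. Let $\rho,\rho'$ be the rays leaving $T_\Lambda$ towards the attracting ends of $c,c'$. By (b), $h\rho$ and $\rho'$ share initial segments whose lengths tend to infinity. Fix a late term $h_0$ and put $\tilde c=h_0ch_0^{-1}$. The axes of $\tilde c$ and $c'$ share a long, equally oriented segment. So $u=c'^{-\tau}\tilde c^{\,\tau'}$ fixes a long segment of the axis of $c'$. By (a), $u$ commutes with $c'$, and hence it fixes the whole axis.

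If $u^j\in H$ for some $j\ge1$, then $Hc^{\tau'ji}h_0^{-1}=H\tilde c^{\,\tau'ji}=Hc'^{\,\tau ji}$ for all $i\in\Z$, and the lines are parallel. Otherwise $q(u)\ne0$. Moreover, the edges of the axis of $c'$ then have trivial stabilizers in $H$, because their stabilizers in $G$ are cyclic and contain $u$. For all late terms, $hh_0^{-1}$ fixes such an edge, so $h=h_0$. Now \eqref{eq:close} gives $q(c)k-q(c')k'=o(k+k')$. Together with $\tau k-\tau'k'=o(k+k')$, this forces $q(u)=\tau'q(c)-\tau q(c')=0$, a contradiction.
\end{proof}

\section{The distortion of tame subgroups}\label{sec:tame}

\subsection{Lower bound}

\begin{lem}\label{lem:horizontal}
Let $\phi$ be UPG and let $P$ be horizontal for $H$. Then $K=H\cap P$ is free and undistorted in $H$. Consequently $\deg P\le d$ and $\Delta^G_H\succeq\Delta^G_K\simeq n^{\deg P+1}$.
\end{lem}

\begin{proof}
The second assertion follows from the first by (F2) and (F3). We prove the first by induction on the rank of $F$. If $F=1$, then $K=1$. Otherwise use \eqref{eq:split}. If $P$ fixes a vertex $v$, apply the inductive hypothesis to $H_v\le G_v$. If $K$ fixes a vertex and $P$ does not, then the fixed tree of $K$ contains an edge. So $q$ is injective on $K$, which is therefore cyclic and undistorted.

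In the remaining case the minimal subtree $T_K$ is $P$-invariant, and $K\backslash T_K$ is finite. So the stabilizer in $P$ of each edge or vertex of $T_K$ has infinite image in $P/K$. For an edge $E$ of $T_K$, the subgroup $P_E$ of $G_E\cong\Z$ is thus non-trivial and meets $H$ trivially. Hence $H_E=1$. It follows that $K$ is a free product of finitely many vertex stabilizers $K_v$ and a free group. Each $P_v$ is horizontal for $H_v$. By induction $K_v$ is free and undistorted in $H_v$, hence in $H$. In particular $K$ is free.

Fix a vertex $o'\in T_K$, and let $w\in K$ have length $n$ in $H$. A shortest word for $w$ gives a path of length at most $Cn$ from $o'$ to $wo'$. Its first crossings of the edges of $[o',wo']$ occur in their natural order. Write these edges as $k_iE_i$ for $1\le i\le m$, with $k_i\in K$ and $E_i$ in a fixed finite set, and put $k_0=1$, $k_{m+1}=w$. By Lemma~\ref{lem:cross}, $\sum_i|k_i^{-1}k_{i+1}|_H\le Cn$. Each $k_i^{-1}k_{i+1}$ lies in one of finitely many sets $k'K_vk''$, so its length in $K$ is at most $C|k_i^{-1}k_{i+1}|_H+C$. Hence $|w|_K\le Cn$.
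\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
If $\phi$ is UPG and $H$ is tame, then $\Delta^G_H\preceq n^{e+1}$, where $e=e(H)$.
\end{prop}

\begin{proof}
We again use induction, the case $F=1$ being trivial. Since $H$ has no dilation, the vertex spaces are tame by Proposition~\ref{prop:dich}, and Section~\ref{sub:elliptic} applies by Lemma~\ref{lem:exp}. A horizontal subgroup for $H_v$ in $G_v$ is horizontal for $H$. So by induction the distortion of $H_v$ in $G_v$ is $\preceq n^{e+1}$.

Let $\cL$ consist of the edge lines of a core. For $\ell\in\cL$ choose $g_\ell$ with $Hg_\ell=\ell(0)$. If $\ell$ is open, then $g_\ell\langle K_\ell,c_\ell^{p_\ell}\rangle g_\ell^{-1}$ is horizontal for $H$ by Lemma~\ref{lem:elliptic}, and it meets $H$ in $g_\ell K_\ell g_\ell^{-1}$. So $\Delta^G_{K_\ell}\preceq n^{e+1}$ by Lemma~\ref{lem:horizontal}.

Let $h\in H$ with $|h|_G\le n$. Its reduced path from the base point gives $h=\kappa_0a^{\varepsilon_1}\cdots a^{\varepsilon_m}\kappa_m$, as in \eqref{eq:kappa}. Each factor carries a point $\ell(0)$ to a point $\ell'(0)$, and multiplying it by $g_\ell$ and $g_{\ell'}^{-1}$ turns it into an element of $H$. We bound the lengths of these elements, after grouping some of them. The syllables $v_0$ and $v_m$ are low.

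If $v_i$ is low, then $\kappa_i$ has length at most $C(|v_i|+1)$ in its vertex group. Up to bounded factors it is an element of one of finitely many groups $H_v$. So it contributes at most $C(|v_i|+1)^{e+1}$.

Let $v_i,\dots,v_{i'}$ be a maximal run of syllables that are not low. By Lemma~\ref{lem:syll}, the product
\[
\kappa_ia^{\varepsilon_{i+1}}\cdots a^{\varepsilon_{i'}}\kappa_{i'}=c_{\ell_i}^{\,j_i}\,v_ia^{\varepsilon_{i+1}}\cdots a^{\varepsilon_{i'}}v_{i'}\,c_{\ell'_{i'}}^{-j_{i'+1}}
\]
is a transition. So it is an element of $K_{\ell_i}$ times one of finitely many fixed transitions. Since $v_{i-1}$ and $v_{i'+1}$ are low, its length in $G$ is at most $Cn'$, where $n'=\sum_{r=i-1}^{i'+1}(|v_r|+1)$. Thus the run contributes at most $Cn'^{\,e+1}$.

Each syllable is counted at most three times. Summing and using \eqref{eq:length} gives $|h|_H\le C(n+1)^{e+1}$.
\end{proof}

\subsection{The dichotomy}

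\begin{proof}[Proof of Theorem~\ref{thm:A}]
For UPG automorphisms, combine Proposition~\ref{prop:dich}, Lemma~\ref{lem:horizontal} and Proposition~\ref{prop:upper}. In general, choose $m$ such that $\phi^m$ is UPG, and put $G'=q^{-1}(m\Z)$ and $H'=H\cap G'$. Then $\Delta^G_H\simeq\Delta^{G'}_{H'}$.

A dilation of $H'$ is a dilation of $H$. If $(c,g,p,p')$ is a dilation of $H$, then $Hc^{p^mk}g^m=Hc^{p'^mk}$ for all $k$, so $(c^m,g^m,p^m,p'^m)$ is a dilation of $H'$. A horizontal subgroup for $H'$ is horizontal for $H$. If $P$ is horizontal for $H$, then $P\cap G'$ is horizontal for $H'$. So $H\cap P$ is torsion-free and virtually free, hence free, and $\deg P=\deg(P\cap G')$ by (F1). Thus $e(H)=e(H')$, and (1) and (2) follow. By (F2) and (F3), each of $n,\dots,n^{d+1}$ is the distortion of the fibre of a free-by-cyclic subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
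The group $G$ is hyperbolic relative to finitely many free-by-cyclic subgroups with polynomially growing monodromy \cite{DL22,Gho23}. We first show that $H$ is relatively quasiconvex, by an argument of a known type (compare \cite{Kap01,GP16}). Include the generators of $H$ among those of $G$. By \cite[Theorem~3.26]{Osi06} there is $\mu$ such that, in any geodesic triangle of the relative Cayley graph, each vertex of one side is within word distance $\mu$ of a vertex of another side.

Let $h_0,\dots,h_N$ be a geodesic in $H$, and let $x$ be a vertex of a relative geodesic from $h_0$ to $h_N$. Let $R\ge1$ be the word distance from $x$ to $\{h_i\}$. Cut the sequence at its first and last visits to each ball $B(x,2^rR)$, $r\ge0$. This gives one central part of level $0$ and at most two non-trivial parts of each level $r\ge1$. A part of level $r$ has at most $\Delta^G_H(2^{r+1}R)$ steps and stays at distance at least $2^{r-1}R-1$ from $x$. Use thin triangles first to split off the parts in order of increasing level, and then to bisect one part repeatedly. For some $r$ we obtain
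\[
2^{r-1}R-1\le\mu\bigl(r+3+\log_2\Delta^G_H(2^{r+1}R)\bigr).
\]
Since $\log\Delta^G_H(n)=o(n)$, this bounds $R$. So $H$ is relatively quasiconvex.

By \cite[Theorem~1.4]{Hru10}, $\Delta^G_H$ lies between $f$ and its superadditive closure, where $f$ is the maximum of the distortions of the infinite intersections of $H$ with peripheral subgroups, taken in those subgroups. These intersections are finitely generated and fall into finitely many conjugacy classes. As $f\preceq\Delta^G_H$ is subexponential, Theorem~\ref{thm:A} gives $f\simeq n^j$. The superadditive closure is then also $\simeq n^j$.
\end{proof}

\section{Counter machines and permutations of the integers}\label{sec:machines}

A \emph{rule} is a map $pn+i\mapsto p'n+i'$ $(n\in\Z)$ with $p,p'\ge1$. A permutation of $\Z$ is \emph{piecewise affine} if it is a disjoint union of finitely many rules.

\begin{prop}\label{prop:perm}
Let $M$ be a counter machine with space function $S$. There are a piecewise affine permutation $\sigma$, integers $N,C,i_0$, and three distinct infinite orbits $\alpha_m=\sigma^m(\alpha_0)$, $\beta_m=\sigma^m(\beta_0)$, $\gamma_m=\sigma^m(\gamma_0)$ with the following properties.
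\begin{enumerate}
\item $\sigma(Nx)=2Nx$ for all $x$. Moreover $\beta_m=N2^m$ for $m\ge0$, $\beta_m=N2^{|m|-1}+1$ for $m<0$, and $\gamma_m=Nm+2$ for all $m$.
\item For each $n$ there are $0\le k\le n$ and $m\ge2^{S(n)}$ with $|\alpha_m-\beta_k|\le N$.
\item If $n\ge1$ and $|\alpha_m|\le2^n$, then $|m|\le2^{CS(n)}$, and $|\alpha_j|\le2^{CS(n)}$ for all $j$ between $0$ and $m$.
\item $N2^k+i_0$ is one of the $\alpha_m$ if and only if $M$ halts on $k$. Its orbit is also infinite if $\spc(k)=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: controlling all configurations.} We may assume that $M$ changes one counter at a time, performing decrements first. Build a machine $M'$ with the counters of $M$, called work counters, and three more counters $I,I',R$. It has three phases.
\begin{itemize}
\item \emph{Reset.} Move the contents of the work counters to $R$, and that of $I'$ to $I$, one unit at a time. When the work counters and $I'$ all vanish, add $1$ to $R$ and go to Load.
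\item \emph{Load.} While $I>0$, move a unit from $I$ to $I'$ and a unit from $R$ to the first work counter. Then go to Run, in the initial state of $M$.
\item \emph{Run.} Execute $M$, taking each increment from $R$ and returning each decrement to $R$. If $M$ halts, enter the halting state $*$.
\end{itemize}
Whenever a unit is needed from $R$ and $R=0$, go to Reset.

The \emph{size} of a configuration is the sum of its counters. It changes only at the end of Reset, where it grows by $1$. The sum $k=I+I'$ never changes. After a completed Reset, $M'$ simulates $M$ on input $k$ for as long as the reserve $R$ suffices. Therefore:
\begin{enumerate}
\item[(a)] started in Reset with $I=k$ and all other counters zero, $M'$ halts if and only if $M$ halts on $k$, and then its final size is at least $\spc(k)$;
\item[(b)] if an \emph{arbitrary} configuration of size at most $n$ leads to $*$, then the final size is at most $\max\{n+1,\,k+\spc(k)\}$ for some halting input $k\le n$, or at most $n$. In either case it is at most $2S(n)+1$.
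\end{enumerate}

\emph{Step 2: encoding.} Assign distinct primes to the counters, with $2$ assigned to $I$. A non-zero integer $x$ encodes the configuration of counters given by the exponents of these primes in $x$. Let $\mathcal V$ be the set of pairs (state, integer). A zero test is a congruence condition on $x$, and a step multiplies $x$ by a positive rational. So $M'$ defines a map $\pi\colon\mathcal V\setminus(\{*\}\times\Z)\to\mathcal V$, given by finitely many rules between copies of $\Z$. It preserves $x=0$, as well as the sign of $x$ and the part of $x$ coprime to the chosen primes.

Call $v$ a \emph{child} of $\pi(v)$. Each rule is injective, so an ordering of the rules orders the children of every point. Let $\mathcal T_x$ be the tree consisting of $(*,x)$ and its descendants. Since $\pi$ never decreases the size, every integer occurring in $\mathcal T_x$ has absolute value at most $|x|^C$. In particular $\mathcal T_x$ is finite.

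\emph{Step 3: traversal.} Define $\sigma$ on $\mathcal V\times\{\mathrm{in},\mathrm{out}\}$ as follows.
\begin{itemize}
\item $(v,\mathrm{in})$ goes to $(v',\mathrm{in})$ if $v$ has a first child $v'$, and to $(v,\mathrm{out})$ if $v$ has no child.
\item If the state of $v$ is not $*$, then $(v,\mathrm{out})$ goes to $(v',\mathrm{in})$ if $v$ has a next sibling $v'$, and to $(\pi(v),\mathrm{out})$ otherwise.
\item $((*,x),\mathrm{out})$ goes to $((*,x+1),\mathrm{in})$.
\end{itemize}
This is a bijection. Its inverse is obtained by exchanging in with out, reversing the orders, and replacing $x+1$ by $x-1$. The case that applies depends only on the state, the flag and a residue of $x$, so $\sigma$ is given by finitely many rules.

Add three further copies of $\Z$, numbered $0,1,2$, with the rules
\[
(0,x)\mapsto(0,2x),\quad(1,2x)\mapsto(1,x),\quad(1,2x+1)\mapsto(0,2x+1),\quad(2,x)\mapsto(2,x+1).
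\]
Number the other copies from $3$ to $N-1$, and identify $(i,x)$ with $Nx+i$. Now $\sigma$ is a piecewise affine permutation of $\Z$, and (1) holds with $\beta_0=(0,1)$ and $\gamma_0=(2,0)$.

Let $\alpha_0=((*,0),\mathrm{in})$. Its orbit runs through the depth-first traversals of the trees $\mathcal T_x$, $x\in\Z$, in order. If $\alpha_m$ belongs to $\mathcal T_x$, then $|m|\ge|x|$. If $S(n)=\spc(k)$ for a halting input $k\le n$, then by (a) the point $(\mathrm{Reset},2^k)$ lies in some $\mathcal T_x$ with $x\ge2^{S(n)}$. If $S(n)=n$, use the point $(*,2^n)$ instead. This proves (2).

If $|\alpha_m|\le2^n$, then by (b) $\alpha_m$ belongs to some $\mathcal T_x$ with $|x|\le2^{CS(n)}$. The $\alpha_j$ with $j$ between $0$ and $m$ belong to trees $\mathcal T_{x'}$ with $|x'|\le|x|$. So they are bounded by $2^{CS(n)}$, and since they are distinct, so is $|m|$. This proves (3).

For (4), let $i_0$ be the number of the copy $(\mathrm{Reset},\mathrm{out})$. The first assertion is (a). If $\spc(k)=\infty$, then the points $v_j=\pi^j(\mathrm{Reset},2^k)$ have unbounded size and so are distinct. The descendants of each form a finite tree. Hence the orbit of $(v_0,\mathrm{out})$ visits every $(v_j,\mathrm{out})$.
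\end{proof}

\section{Realizing a machine by a subgroup}\label{sec:real}

Suppose we are given the following data.
\begin{enumerate}
\item[(H1)] A group $A$ and $t,s\in A$ such that, for all coprime $p,p'\ge1$, there is an epimorphism $A\to\Z$ with $t\mapsto p$, $s\mapsto p'$ and finitely generated free kernel.
\item[(H2)] A group $D$, an element $b\in D$, and an epimorphism $\delta\colon D\to\Z/2\times\Z$ with $\delta(b)=(0,1)$, whose kernel $L$ is non-trivial, finitely generated and free.
\end{enumerate}
Let $\Phi(n)\ge n$ be a non-decreasing function such that each of these kernels has distortion $\preceq\Phi$ in $A$ or $D$. Put
\[
B=\langle A,b\mid b^{-1}tb=s\rangle,\qquad\Gamma=B*_{\langle b\rangle}D .
\]
We generate $\Gamma$ by $b$, by a finite generating set of $A$ containing $t$ and $s$, and by finitely many elements of $\delta^{-1}(\Z/2\times\{0\})$. There is a homomorphism $\chi\colon\Gamma\to\Z$ sending $b$ to $1$ and the other generators to $0$.

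\begin{prop}\label{prop:real}
Let $S$ be the space function of a counter machine, and let $\nu(n)=n$ or $\nu(n)=2^n$. Then $\Gamma$ has a free subgroup $H$ of finite rank with
\[
2^{S(\nu(n))}\ \preceq\ \Delta^\Gamma_H(n)\ \preceq\ \Phi\bigl(2^{CS(\nu(n))}\bigr)^3 .
\]
\end{prop}

\subsection{An action of $B$}
Let $\sigma$ be given by Proposition~\ref{prop:perm}, and let $Q$ be a common multiple of all the numbers $p,p'$ in its rules. Write $Z(p,p')$ for a copy of $\Z$ on which $A$ acts by translations through the epimorphism in (H1). Let $Y$ be the disjoint union of $Z_0=Z(1,Q)$, of $Z_1=Z(Q,1)$, and of two sets
\[
Z_\rho=Z(1,Q/p),\qquad Z'_\rho=Z(Q/p',1)
\]
for each rule $\rho\colon pn+i\mapsto p'n+i'$. Let $b$ send $x\in Z_0$ to $x\in Z_1$, and
\[
pn+i\in Z_1\ \longmapsto\ n\in Z_\rho\ \longmapsto\ n\in Z'_\rho\ \longmapsto\ p'n+i'\in Z_0 .
\]
This is a permutation of $Y$, and $ytb=ybs$ in each of the four cases. So $B$ acts transitively on $Y$, and $b^4$ acts on $Z_0$ as $\sigma$.

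The groups $A$ and $\langle t\rangle$ have finitely many orbits in $Y$, all infinite. So the stabilizer $J$ of $\alpha_0\in Z_0$ splits as a finite graph of groups with trivial edge groups, whose vertex groups are conjugates of kernels from (H1). In particular $J$ is free of finite rank. Write $|y|$ for the absolute value of the integer underlying $y\in Y$.

\begin{lem}\label{lem:Y}
\begin{enumerate}
\item The function $\xi(y)=\log_2(2+|y|)$ is Lipschitz on $Y$, and $\dist(\alpha_0,y)\le C\xi(y)$.
\item A loop at $\alpha_0$ of length at most $R$, on which $|y|\le R$, represents an element of length at most $CR\,\Phi(CR)$ in $J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each generator acts by finitely many affine maps. On $Z_0$, the element $t$ adds $1$ and $b^4$ doubles the multiples of $N$, so binary expansions give the required paths.

(2) Fix one $b$-edge in each $\langle t\rangle$-orbit of such edges. Using $b=t^jbs^{-j}$ with $|j|\le CR$, slide every $b$-edge of the loop to the fixed one. This leaves at most $R+1$ syllables in $A$. Each has length at most $CR$ and joins two points of a fixed finite set. So each is, up to a bounded factor, an element of one of finitely many kernels.
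\end{proof}

\subsection{Gluing}
Let $D$ act on $W=\Z/2\times\Z$ through $\delta$. Take finitely many copies of $Y$ and $W$, called \emph{pieces}. Identify, $b$-equivariantly, finitely many pairs of infinite $\langle b\rangle$-orbits, each pair having one orbit in a copy of $Y$ and one in a copy of $W$. Assume that no orbit is used twice and that the incidence graph of the pieces is a tree. The Schreier graphs of the pieces combine to a labelled graph $\mathcal Y$. Choose an \emph{origin} on each identified orbit, and take one origin as base point. Let $H\le\Gamma$ be the group of labels of loops at the base point.

\begin{lem}\label{lem:glue}
The group $H$ is the free product of one conjugate of $J$ or $L$ for each piece. Every $h\in H$ is the label of a loop in $\mathcal Y$ of length $|h|_\Gamma$.
\end{lem}

\begin{proof}
Inserting words $b^{-j}b^j$, we can make any loop change pieces only at origins. So $H$ is a quotient of the fundamental group of the tree of groups whose vertex groups are the stabilizers of the pieces and whose edge groups are trivial. A non-trivial reduced loop in this tree of groups gives a product of syllables lying alternately in $B$ and $D$. Each syllable either joins two different $\langle b\rangle$-orbits, or is a non-trivial element fixing an origin. In neither case does it lie in $\langle b\rangle$. The normal form theorem for amalgams now gives the first assertion.

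It also shows that every $h\ne1$ has a reduced form $g_1\cdots g_r$ labelling a loop. Any other reduced form of $h$ has syllables $b^{-j_{i-1}}g_ib^{j_i}$ with $j_0=j_r=0$, so it too labels a loop. Take a geodesic word for $h$ with the fewest letters other than $b^{\pm1}$. A subword representing $b^j$ has length at least $|j|$, as $\chi$ shows, so it is the word $b^j$. Hence this geodesic word splits into the syllables of a reduced form.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}
Put $\alpha(j)=\alpha_0b^j$, $\beta(j)=\beta_0b^j$ and $\gamma(j)=\gamma_0b^j$. Thus $\alpha(4m)=\alpha_m$, and likewise for $\beta$ and $\gamma$. If $\nu(n)=n$, use two pieces $Y$ and $W$, and identify $\alpha(j)\in Y$ with $(0,j)\in W$. If $\nu(n)=2^n$, add two more pieces $W'$ and $Y'$, and also identify
\[
\beta(j)\in Y\ \text{ with }\ (0,j)\in W',\qquad(1,j)\in W'\ \text{ with }\ \gamma(j)\in Y' .
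\]
The origins are at $j=0$, and the base point is $\alpha_0\in Y$. By Lemma~\ref{lem:glue}, $H$ is free of finite rank, and $H=H^-*L$, where $H^-$ comes from the pieces other than $W$.

\emph{Lower bound.} For $0\le k\le\nu(n)$, the point $\beta_k\in Y$ can be reached from $\alpha_0$ in at most $Cn$ steps, using only pieces other than $W$. If $\nu(n)=n$, this is Lemma~\ref{lem:Y}(1). If $\nu(n)=2^n$, cross $W'$ at $j=0$, travel to $\gamma_k\in Y'$ in $Cn$ steps by the same lemma, and cross back at $j=4k$.

By Proposition~\ref{prop:perm}(2), there is thus such a path, with label $g$ and length at most $Cn$, ending at some $\alpha_m$ with $m\ge2^{S(\nu(n))}$. Then $g_0=gb^{-4m}\in H^-$. Fix $y\in L\setminus\{1\}$. The element
\[
h=gyg^{-1}=g_0\,(b^{4m}yb^{-4m})\,g_0^{-1}\in H^-*L
\]
has length at most $Cn$ in $\Gamma$. With respect to generators adapted to the free product,
\[
|h|_H\ge|g_0|_{H^-}\ge|\chi(g_0)|/C\ge(4m-Cn)/C .
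\]

\emph{Upper bound.} Define a function $\eta$ on the pieces. On $Y$, let $\eta=\xi$ if $\nu(n)=n$, and $\eta=\log_2\xi$ if $\nu(n)=2^n$. On $W$, let $\eta(i,j)=\eta(\alpha(j))$. On $W'$, let $\eta(i,j)=\log_2(2+|j|)$. On $Y'$, let $\eta=\xi$. This function is Lipschitz on each piece. By Proposition~\ref{prop:perm}(1), its two values at an identified point differ by a bounded amount.

Let $h\in H$ with $|h|_\Gamma\le n$. By Lemma~\ref{lem:glue}, $h$ labels a loop of length at most $n$, and $\eta\le Cn$ on this loop. So all its points in $Y$ or $Y'$ satisfy $|y|\le2^{\nu(Cn)}$. Let $R=2^{CS(\nu(Cn))}$, with $C$ large. Suppose the loop changes pieces at parameter $j$ of $\alpha$, $\beta$ or $\gamma$. By Proposition~\ref{prop:perm}(1) and~(3), $|j|\le R$, and $|y|\le R$ on that orbit between $0$ and $j$.

Slide every change of pieces to the origin. We obtain at most $n$ subpaths. Each joins two origins within one piece and has length at most $3R$, and those in $Y$ or $Y'$ satisfy $|y|\le R$. By Lemma~\ref{lem:Y}(2) and the bound on the distortion of $L$, each contributes at most $CR\,\Phi(CR)$ to $|h|_H$. Since $n\le R\le\Phi(R)$, we conclude that $|h|_H\le C\,\Phi(CR)^3$. \qed

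\section{Monodromy of degree at least two}\label{sec:quad}

\subsection{Linear groups}
Let $V$ be the mapping torus of a UPG automorphism of degree $1$. We use the splitting of Andrew--Martino, Dahmani--Touikan and Hagen--Wise, as stated in \cite[Proposition~2.1]{Ngu26}. It gives an action of $V$ on a bipartite tree $T_V$ with these properties.
\begin{itemize}
\item A white vertex $w$ has stabilizer $F_w\times\langle t_w\rangle$, with $F_w$ non-abelian free and $q(t_w)=1$.
\item A black vertex has stabilizer $\Z^2$, which fixes the incident edges and contains $t_w$ for every neighbour $w$. For distinct neighbours $w,w'$ we have $\langle t_w,t_{w'}\rangle\cong\Z^2$.
\item The stabilizers of distinct black neighbours of a white vertex have cyclic intersection.
\end{itemize}
In degree $0$ the group is $(V\cap F)\times\Z$, and we let $T_V$ be a single white vertex.

\begin{lem}\label{lem:B}
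Let $b\in V$ be loxodromic on $T_V$. Then there is a subgroup $A\le V$ satisfying \textup{(H1)}, for which $q|_A$ is the epimorphism with $t,s\mapsto1$, such that $\langle A,b\rangle=\langle A,b\mid b^{-1}tb=s\rangle$.
\end{lem}

\begin{proof}
Let $w_j$, $j\in\Z$, be the successive white vertices on the axis of $b$, numbered so that $b^{-1}w_j=w_{j+m}$ with $m\ge1$. Let $x_j$ be the black vertex between $w_{j-1}$ and $w_j$, and put $t_j=t_{w_j}$. Then $b^{-1}t_jb=t_{j+m}$. The images of $t_{j-1}$ and $t_{j+1}$ in $F_{w_j}$ are non-trivial. They do not commute, since otherwise the stabilizers of $x_j$ and $x_{j+1}$ would share a copy of $\Z^2$. Hence
\[
P_j=\langle t_{j-1},t_j,t_{j+1}\rangle=F(t_{j-1},t_{j+1})\times\langle t_j\rangle .
\]

Let $\mathcal A$ be the abstract group with generators $t_j$ and relations $[t_{j-1},t_j]=1$. It is the fundamental group of a line of groups with vertex groups $P_j$ and edge groups $E_j=\langle t_{j-1},t_j\rangle$. The group $\mathcal A\rtimes\langle b\rangle$ acts on the associated tree $T'$. There is an equivariant map $T'\to T_V$ sending the $j$-th edge to the path $w_{j-1},x_j,w_j$.

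This map is locally injective. Indeed, if $g\in P_j$ fixes $x_j$, then $g$ commutes with $t_{j-1}$, so $g\in E_j$. The same holds for $x_{j+1}$ and $E_{j+1}$. If $gx_j=x_{j+1}$, then $gt_{j-1}g^{-1}$ commutes with $t_{j+1}$, which is impossible in $P_j$. So the map is injective, and the kernel of $\mathcal A\rtimes\langle b\rangle\to V$ fixes $T'$ pointwise. It therefore lies in $P_0$, and is trivial.

Take $A=\langle t_0,\dots,t_m\rangle$, $t=t_0$ and $s=t_m$. Then $\mathcal A\rtimes\langle b\rangle$ is the required HNN extension. For coprime $p,p'$, send $t_0\mapsto p$, $t_m\mapsto p'$ and the other $t_j$ to $1$. The group $A$ is an amalgam of the groups $E_j\cong\Z^2$ along the groups $\langle t_j\rangle$, so the kernel is finitely generated and free by (F4).
\end{proof}

\subsection{Finding the amalgam}

\begin{prop}\label{prop:find}
If $G$ has degree $d\ge2$, then $G$ contains a group $\Gamma$ as in Section~\ref{sec:real}, such that $A$, $D$ and $\Gamma$ are free-by-cyclic and $\Phi$ can be taken to be a polynomial.
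\end{prop}

\begin{proof}
We use induction on the rank of $F$. Pass to a UPG power and split $G$ as in \eqref{eq:split}. The vertex groups have non-trivial fibres, since $F$ is not cyclic. By induction we may assume that they have degree at most $1$.

We claim that $z$ is loxodromic on $T_V$ or $z'$ is loxodromic on $T_{V'}$. For $c,c'\in q^{-1}(1)$, write $c\approx c'$ if $|c^nc'^{-n}|_F=O(n)$ as $n\to+\infty$. This is an equivalence relation, and it is invariant under conjugation by $F$. Commuting elements are equivalent, since then $c^nc'^{-n}=(cc'^{-1})^n$. An elliptic element of $V$ commutes with some $t_w$, and $t_w$ commutes with $t_{w'}$ whenever $w$ and $w'$ have a common neighbour. So all elliptic elements of $V\cap q^{-1}(1)$ are equivalent, and the same holds for $V'$.

Suppose that $z$ and $z'$ are both elliptic. The subgroup $\{x\in F: xzx^{-1}\approx z\}$ then contains $V\cap F$ and $V'\cap F$. In the HNN case it also contains $a$, because $a^{-1}za=z'\approx z$. So it equals $F$. This says that $|z^nxz^{-n}|_F=O(n)$ for every $x\in F$, contradicting $d\ge2$. The claim follows.

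By symmetry, assume that $b=z$ is loxodromic on $T_V$. Let $B=\langle A,b\rangle\le V$ be given by Lemma~\ref{lem:B}. Let $D=aV'a^{-1}$, the stabilizer of the other end of the edge of $T$ fixed by $z$. Then $\Gamma=\langle B,D\rangle=B*_{\langle b\rangle}D$. The element $b$ acts unipotently on $H_1(D\cap F;\Z/2)\ne0$, so there is a $b$-invariant epimorphism $D\cap F\to\Z/2$. Together with $q$, it gives the map $\delta$ of (H2). Two applications of (F4) to $q$ show that $\Gamma$ is free-by-cyclic. By (F1)--(F3), the kernels in (H1) and (H2) have distortion $\preceq n^{d+1}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The subgroup $\Gamma$ of Proposition~\ref{prop:find} is undistorted in $G$ by (F2). Apply Proposition~\ref{prop:real}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wild}]
(1) Write $\theta=i/j$. On input $k$, increase $y$ until $y^j\ge k^i$. To compare the two powers, run in parallel an odometer with $j$ digits in base $y$ and one with $i$ digits in base $k$. This counter machine has $n^\theta/C\le S(n)\le Cn^\theta+C$. Apply Theorem~\ref{thm:B} with $f=2^{S(n)}$.

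For the remaining parts we use only that the free-by-cyclic group $G$ contains an undistorted group $\Gamma$ as in Section~\ref{sec:real}, with $\Phi(n)=2^n$.

(2) The hypotheses imply that any fixed iterate of the exponential, applied to $Cf(Cn+C)$, is $\preceq f$. Suppose that $f$ is equivalent to the space function of a Turing machine. Encode an input $w$ by the integer with binary expansion $1w$, and store the visited parts of the two halves of the tape as numbers with non-zero digits. This standard simulation \cite{FMR68} gives a counter machine with $\log S(2^n)\simeq f(n)$. Proposition~\ref{prop:real}, with $\nu(n)=2^n$, gives a free subgroup with distortion $\simeq f$.

Conversely, let $H$ be finitely generated. Consider the machine which, given a word $w$ in the generators of $G$, lists the words in the generators of $H$ by length until one equals $w$. The normal form in $F\rtimes\Z$ solves the word problem in exponential space. So, up to $\simeq$, the space function of this machine lies between $\Delta^G_H$ and $2^{C(\Delta^G_H(n)+n)}$. If $\Delta^G_H\simeq f$, it is equivalent to $f$.

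(3) Every space function is $\preceq\BB$. By the previous paragraph, so is every $\Delta^G_H$. A machine can simulate the universal machine, count the number $r$ of cells used, and then visit $2^r$ cells. So $2^{\BB}\preceq\BB$, and (2) applies.

(4) Let $H$ be given by Proposition~\ref{prop:real} for a machine $M$ and $\nu(n)=n$. The halting set of $M$ computes $S$, hence an upper bound for $\Delta^G_H$, hence membership in $H$. Conversely, membership in $H$ computes $\Delta^G_H$, hence an upper bound for $S$, hence the halting set. Every recursively enumerable set is a halting set.

Finally, choose $M$ with non-recursive halting set, and let one counter count its steps. Then $\spc(k)=\infty$ whenever $M$ does not halt on $k$. Put $g_k=t^{N2^k+i_0-\alpha_0}$ and $H_k=\langle H,g_kLg_k^{-1}\rangle$, and use Proposition~\ref{prop:perm}(4). If $M$ halts on $k$, then $g_k\in J\langle b\rangle$, so $H_k=H$. Otherwise the $\langle b\rangle$-orbit of $\alpha_0g_k$ is infinite and different from that of $\alpha_0$. Gluing another copy of $W$ along it, Lemma~\ref{lem:glue} gives $H_k\cong H*L$. A finite presentation of $H_k$ would give the rank of its abelianization, and so would decide whether $M$ halts on $k$.
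\end{proof}

\section{Examples}\label{sec:ex}

\begin{exmp}[The third hydra group]
The group $G_3$ of \cite{DR13} is the mapping torus of the automorphism $a_1\mapsto a_1$, $a_2\mapsto a_2a_1$, $a_3\mapsto a_3a_2$, which has degree $2$. As shown there, it has the one-relator presentation
\[
G_3=\langle a,t\mid[[[a,t],t],t]=1\rangle .
\]
The hydra subgroup of $G_3$ has distortion $A_3$. By Corollary~\ref{cor:wild}, the same group has a free subgroup of finite rank with distortion $\BB$ and unsolvable membership problem.
\end{exmp}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let
\[
U=ts\,t^2s^2\cdots t^{10}s^{10},\qquad U'=st\,s^2t^2\cdots s^{10}t^{10},\qquad A=\langle t,s\mid U=U'\rangle .
\]
The words $U$ and $U'$ have the same exponent sums, so $t,s$ give a basis of $H_1(A)\cong\Z^2$.

The relator $UU'^{-1}$ is cyclically reduced of length $220$. The four two-letter subwords at which the sign changes, in the cyclic relator and its inverse, are distinct. So a piece is a positive or negative word. Two consecutive complete syllables of $U$ or $U'$ determine both the word and the position. So a piece has at most three syllables, and length at most $30<220/6$. Thus the presentation is $C'(1/6)$, and $A$ is torsion-free and hyperbolic.

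For coprime $p,p'\ge1$, map the presentation complex to the circle with $t\mapsto p$ and $s\mapsto p'$. The $2$-cell has a single minimum and a single maximum. The words $U,U'$ begin with different letters and end with different letters, so the ascending and descending links are single edges. By Morse theory \cite{BB97}, the infinite cyclic cover is homotopy equivalent to a level set, which is a finite graph. This proves (H1).

Now put
\[
B=\langle A,b\mid b^{-1}tb=s\rangle,\qquad G=\langle B,c\mid c^{-1}tc=b\rangle .
\]
Eliminating $s$ and $b$ gives a one-relator presentation of $G$ on $t$ and $c$. By (F4), applied to the homomorphism sending $t,s,b,c$ to $1$, the group $G$ is free-by-cyclic.

An HNN extension of a torsion-free hyperbolic group along two maximal cyclic subgroups is hyperbolic, provided no conjugate of the first meets the second non-trivially \cite{KM98}. These conditions hold for $t,s\in A$, which form a basis of $H_1(A)$. They then hold for $t,b\in B$, which form a basis of $H_1(B)\cong\Z^2$. Hence $G$ is hyperbolic.

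Let $D=c^{-1}Ac$, and define $\delta$ by $b=c^{-1}tc\mapsto(0,1)$ and $c^{-1}sc\mapsto(1,1)$. Its kernel has index two in a conjugate of a kernel from (H1), so (H2) holds. By Britton's lemma, $\Gamma=\langle B,D\rangle=B*_{\langle b\rangle}D$. This group is free-by-cyclic by (F4), hence undistorted by (F2). By (F3) we may take $\Phi(n)=2^n$. The proof of Corollary~\ref{cor:wild}(2)--(4) therefore applies to $G$.
\end{proof}

\begin{thebibliography}{KWM05}

\bibitem[BB97]{BB97} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BFH00]{BFH00} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\mathrm{Out}(F_n)$ I}, Ann. of Math. 151 (2000).

\bibitem[BFH05]{BFH05} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\mathrm{Out}(F_n)$ II: a Kolchin type theorem}, Ann. of Math. 161 (2005).

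\bibitem[BDR13]{BDR13} N.~Brady, W.~Dison and T.~Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. 7 (2013).

\bibitem[Con72]{Con72} J.~H.~Conway, \emph{Unpredictable iterations}, Proc. Number Theory Conference, Boulder, 1972.

\bibitem[DL22]{DL22} F.~Dahmani and R.~Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).

\bibitem[DR25]{DR25} P.~Dani and T.~Riley, \emph{Fractional distortion in hyperbolic groups}, 2025.

\bibitem[DR26]{DR26} P.~Dani and T.~Riley, \emph{The distortion of finitely generated subgroups in hyperbolic groups}, arXiv:2611.26326.

\bibitem[DR13]{DR13} W.~Dison and T.~Riley, \emph{Hydra groups}, Comment. Math. Helv. 88 (2013).

\bibitem[FMR68]{FMR68} P.~Fischer, A.~Meyer and A.~Rosenberg, \emph{Counter machines and counter languages}, Math. Systems Theory 2 (1968).

\bibitem[GP16]{GP16} V.~Gerasimov and L.~Potyagailo, \emph{Quasiconvexity in relatively hyperbolic groups}, J. Reine Angew. Math. 710 (2016).

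\bibitem[Ger94]{Ger94} S.~M.~Gersten, \emph{Quadratic divergence of geodesics in $\mathrm{CAT}(0)$ spaces}, Geom. Funct. Anal. 4 (1994).

\bibitem[Gho23]{Gho23} P.~Ghosh, \emph{Relative hyperbolicity of free-by-cyclic extensions}, Compos. Math. 159 (2023).

\bibitem[Gra20]{Gra20} R.~D.~Gray, \emph{Undecidability of the word problem for one-relator inverse monoids via right-angled Artin subgroups of one-relator groups}, Invent. Math. 219 (2020).

\bibitem[HW21]{HW21} F.~Haglund and D.~T.~Wise, \emph{A note on finiteness properties of graphs of groups}, Proc. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem[Hru10]{Hru10} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem[HN19]{HN19} G.~C.~Hruska and H.~T.~Nguyen, \emph{Distortion of surfaces in graph manifolds}, Algebr. Geom. Topol. 19 (2019).

\bibitem[Kap01]{Kap01} I.~Kapovich, \emph{The combination theorem and quasiconvexity}, Internat. J. Algebra Comput. 11 (2001).

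\bibitem[KWM05]{KWM05} I.~Kapovich, R.~Weidmann and A.~Myasnikov, \emph{Foldings, graphs of groups and the membership problem}, Internat. J. Algebra Comput. 15 (2005).

\bibitem[Kaz26]{Kaz26} I.~Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.

\bibitem[KM98]{KM98} O.~Kharlampovich and A.~Myasnikov, \emph{Hyperbolic groups and free constructions}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[LMT00]{LMT00} K.-J.~Lange, P.~McKenzie and A.~Tapp, \emph{Reversible space equals deterministic space}, J. Comput. System Sci. 60 (2000).

\bibitem[Lin25]{Lin25} M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[Mac02]{Mac02} N.~Macura, \emph{Detour functions and quasi-isometries}, Q. J. Math. 53 (2002).

\bibitem[Mut24]{Mut24} J.~P.~Mutanguha, \emph{On polynomial free-by-cyclic groups}, arXiv:2412.16150.

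\bibitem[Ngu26]{Ngu26} H.~T.~Nguyen, \emph{Subgroup distortion in free-by-cyclic groups with linearly growing monodromy}, arXiv:2611.16111.

\bibitem[Osi06]{Osi06} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[Rip82]{Rip82} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\end{thebibliography}

\end{document}
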